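# Chord diagrams detect orientation in every odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a chord diagram need not equal its reverse modulo the four-term and one-term relations. This holds over $\mathbb Z$, and over $\mathbb F_p$ for every odd prime $p$. In every large degree $n$ there are at least $2^{\sqrt n/(2p)}$ independent primitive classes over $\mathbb F_p$ that change sign under reversal. It follows that two standard conjectures, that rational Vassiliev invariants do not detect orientation and that the integral group of chord diagrams is torsion-free, cannot both be true. The proof twists the $\mathfrak{gl}$ weight system, written as a state sum over permutations, by a factor that is trivial on involutions and distinguishes a longer cycle from its inverse.

## 1. Introduction

Let $\mathcal A_n$ be the abelian group generated by chord diagrams with $n$ chords on an oriented circle, modulo the four-term (4T) and one-term (1T) relations. Reversing the circle gives an involution $D\mapsto\overline D$ of $\mathcal A_n$. A *weight system* is a homomorphism $W$ from $\mathcal A_n$ to a coefficient ring. It is *odd* if $W(\overline D)=-W(D)$.

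> **Problem.** Is $\overline D=D$ for every chord diagram $D$?

This is the combinatorial form of the question whether Vassiliev invariants detect the orientation of knots. With rational coefficients the two questions are equivalent, by Kontsevich's theorem. The *odd Vassiliev conjecture* says that $\overline D=D$ in $\mathcal A_n\otimes\mathbb Q$. Equivalently, open Jacobi diagrams with an odd number of legs vanish over $\mathbb Q$ [BN, Oh].

### Previous results

For one circle, the known results all give symmetry.

- Invariants coming from complex semisimple Lie algebras do not detect orientation; see [Ku1].
- Kneissler [Kn] verified the rational conjecture for $n\le12$. He also showed that the primitive part has no 2-torsion in these degrees.
- Connected diagrams with an odd number of legs vanish over $\mathbb Q$ if they have one leg (Vogel [Vo]), at most three loops (Moskovich and Ohtsuki [MO]), or four loops (Kuperberg [Ku2], 2026).

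Asymmetry was known for links: for closed links with at least six components (Lin [Li]), and for string links with at least two components (Duzhin and Karev [DK]). To my knowledge, no chord diagram on one circle was known to differ from its reverse, with any coefficients.

### New results

We answer the Problem negatively over $\mathbb Z$ and in every odd characteristic.

**Theorem A.** *For every odd prime $p$ there is a chord diagram $D$ with $n<28p^2$ chords such that $D\ne\overline D$ in $\mathcal A_n\otimes\mathbb F_p$. In particular $D\neq\overline D$ in $\mathcal A_n$, and there is a nonzero odd weight system with values in $\mathbb F_p$.*

**Theorem B.** *Let $p$ be an odd prime. For all sufficiently large $n$, the elements $X-\overline X$, with $X$ a connected Jacobi diagram of degree $n$, span a subspace of $\mathcal A_n\otimes\mathbb F_p$ of dimension at least $2^{\sqrt n/(2p)}$.*

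For comparison, Dasbach's lower bound [Da] for the whole rational primitive space also has the form $e^{c\sqrt n}$.

Ohtsuki's problem list [Oh, §2] records two further conjectures. One says that the integral group of chord diagrams modulo 4T is torsion-free. The other says that every weight system, over any commutative ring, comes from a Vassiliev invariant.

**Corollary C.** *Let $p$ be an odd prime.*

1. *For some odd $u<28p^2$, the integral group of connected four-loop open Jacobi diagrams with $u$ legs, modulo AS and IHX, has an element of order $p$.*
2. *Either rational Vassiliev invariants detect the orientation of some knot, or, for all large $n$, the group $\mathcal A_n$ contains $(\mathbb Z/p)^{t}$ with $t\ge2^{\sqrt n/(2p)}$. The same holds without the 1T relation.*
3. *Either an $\mathbb F_p$-valued Vassiliev invariant of order less than $28p^2$ detects the orientation of some knot, or some $\mathbb F_p$-valued weight system of degree less than $28p^2$ comes from no Vassiliev invariant.*

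We do not settle the rational conjecture or the case $p=2$. We also do not decide which alternative holds in (2) or in (3).

### The method

We phrase our state sum in the permutation language of Kazarian, Krasilnikov, Lando and Shapiro [KKLS], which builds on [KL, Ya]. The $\mathfrak{gl}(N)$ weight system is the restriction, to fixed-point-free involutions, of a function on all permutations:
$$
w(\alpha)=\sum_{i_1,\dots,i_m}E_{i_1i_{\alpha(1)}}\cdots E_{i_mi_{\alpha(m)}} .
$$
Its trace in the standard representation is a sum over colourings of the faces of a hypermap [KKLS, §4.2]. Matrix transposition relates its values on $\alpha$ and on $\alpha^{-1}$ [KKLS, §4.4].

We give each matrix unit a second label in $\mathbb F_{p^2}$. Each cycle of a permutation is then weighted by $1+\varepsilon\Omega$, where $\varepsilon^2=0$ and $\Omega$ is the oriented area of the polygon formed by these labels. The face formula survives, but inverting permutations now also changes the sign of $\varepsilon$. The coefficient of $\varepsilon$ is therefore odd, and the work is to show that it is nonzero.

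We use several other known ideas. The twist is a first-order version of the one in the sine algebra [FFZ]. We adjoin a derivation by the double extension of Medina and Revoy [MR]. We encode legs by polynomials in edge variables, as in [MO, Ku2]. In Section 6 we keep only the surfaces with the most faces, as in [CD, Da].

Throughout, $p$ is an odd prime and $q=p^2$.

## 2. A criterion for asymmetry

Let $\Bbbk$ be a field of characteristic $p$ and let $R=\Bbbk[\varepsilon]/(\varepsilon^2)$. Let $\mathfrak g\neq0$ be a Lie algebra over $R$, free of finite rank, with a perfect symmetric invariant form $\langle\,,\rangle$. Choose dual bases $b_i,b^i$.

We recall the usual weight system $w$ with values in $U(\mathfrak g)$ [BN; CDM, Ch. 6]. Cut the circle, put $\sum b_i\otimes b^i$ on each chord, and multiply along the resulting line. Then $w(D)$ is central and independent of the cut, and $w$ satisfies 4T. The proofs use only the symmetry and invariance of $\sum b_i\otimes b^i$, so they hold over $R$. If $D$ has an isolated chord, then $w(D)$ is a multiple of $C=\sum b_ib^i$.

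A Jacobi diagram $X$ with $u$ legs on the circle expands, by the STU relation, into an integer combination of chord diagrams, which we also call $X$. Put $\langle[y,z],v\rangle$ at each internal vertex and contract along the edges. This gives a tensor $T_X\in\mathfrak g^{\otimes u}$. We use the orientation convention in which STU becomes $yz-zy=[y,z]$. Then $w(X)$ is the image of $T_X$ in $U(\mathfrak g)$. For $d\in\mathfrak g$ put
$$
X(d)=\langle T_X,d^{\otimes u}\rangle\in R .
$$
This number does not depend on the order of the legs, and it respects AS and IHX.

**Lemma 1.** *Let $X$ be an $\mathbb F_p$-linear combination of Jacobi diagrams of degree $n$, all with the same odd number $u$ of legs. If $\langle d,d\rangle=0$ and $X(d)\ne0$, then $X\ne\overline X$ in $\mathcal A_n\otimes\mathbb F_p$.*

*Proof.* Since $\mathfrak g$ is free over $R$, the Poincaré–Birkhoff–Witt theorem gives $\operatorname{gr}U(\mathfrak g)=\operatorname{Sym}(\mathfrak g)$.

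Let $\iota$ be the antiautomorphism of $U(\mathfrak g)$ that equals $-1$ on $\mathfrak g$. A chord diagram has an even number of endpoints, so $w(\overline D)=\iota w(D)$. On $\operatorname{Sym}^u(\mathfrak g)$ the map $\iota$ induces $(-1)^u=-1$. Hence
$$
Y=w(X)-w(\overline X)
$$
lies in $U_{\le u}$ and has symbol $2[T_X]\in\operatorname{Sym}^u(\mathfrak g)$.

Suppose that $X=\overline X$ in $\mathcal A_n\otimes\mathbb F_p$. Then $Y=CY'$ for some $Y'\in U(\mathfrak g)$. The symbol $[C]\in\operatorname{Sym}^2(\mathfrak g)$ is nonzero modulo $\varepsilon$, because the form is perfect and $p\neq2$. So $[C]$ is not a zero divisor in the polynomial ring $\operatorname{Sym}(\mathfrak g)$. It follows that $Y'\in U_{\le u-2}$ and that $2[T_X]$ is a multiple of $[C]$.

Apply the algebra homomorphism $\operatorname{Sym}(\mathfrak g)\to R$ given by $y\mapsto\langle y,d\rangle$. It sends $[C]$ to $\langle d,d\rangle=0$ and $[T_X]$ to $X(d)$. Thus $2X(d)=0$, a contradiction. ∎

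## 3. A twisted matrix algebra

Let $K=\mathbb F_q$ and
$$
\omega(a,b)=ab^p-a^pb\qquad(a,b\in K).
$$
This form is biadditive and alternating. It is nonzero, since $\omega(1,t)\ne0$ for $t\notin\mathbb F_p$.

Let $L$ be a finite set of *colours*. Let $\Bbbk$ be a field containing $K$ and elements $x_i$, $i\in L$, that are algebraically independent over $K$. Let $M$ be the free $R$-module with basis $E^a_{ij}$, where $a\in K$ and $i,j\in L$. Define
$$
E^a_{ij}E^b_{kl}=\delta_{jk}\,\bigl(1+\varepsilon\omega(a,b)\bigr)E^{a+b}_{il},
\qquad
\operatorname{tr}E^a_{ij}=\delta_{a,0}\,\delta_{ij}.
$$
The product is associative because $\omega$ is biadditive. Since $\omega(a,-a)=0$, the form $\langle m,m'\rangle=\operatorname{tr}(mm')$ is symmetric and perfect. The basis vector dual to $E=E^a_{ij}$ is $E^*=E^{-a}_{ji}$.

Define
$$
\partial E^a_{ij}=(a+x_i-x_j)\,E^a_{ij}.
$$
This is a derivation of $M$. It satisfies $\operatorname{tr}\circ\,\partial=0$, so it is skew for the form. Positive characteristic is essential here, because the finite group $K$ must embed additively in the ground field.

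Put $\mathfrak g_L=Rd\oplus M\oplus Rc$, with $c$ central and
$$
[d,m]=\partial m,\qquad [m,m']=mm'-m'm+\langle\partial m,m'\rangle c .
$$
The Jacobi identity for three elements of $M$ follows from $\operatorname{tr}\partial\bigl((mm'-m'm)m''\bigr)=0$. For $d,m,m'$ it follows from the fact that $\partial$ is a skew derivation.

Extend the form by $\langle c,d\rangle=1$, $\langle c,c\rangle=\langle d,d\rangle=0$ and $c,d\perp M$. The trilinear form $\langle[y,z],v\rangle$ vanishes if an argument is $c$ or if two arguments are $d$. Moreover,
$$
\langle[m,m'],m''\rangle=\operatorname{tr}(mm'm''-m'mm''),\qquad
\langle[d,m],m'\rangle=\langle\partial m,m'\rangle=\langle[m,m'],d\rangle. \tag{1}
$$
So this trilinear form is alternating, and $\langle\,,\rangle$ is invariant. Lemma 1 therefore applies to $\mathfrak g_L$ and $d$.

## 4. The state sum over permutations

### Pairs of permutations

Let $I$ be a finite set. A *state* $E$ assigns a basis vector $E_e=E^{a_e}_{i_ej_e}$ to each $e\in I$. Write
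$$
y_e(E)=a_e+x_{i_e}-x_{j_e}
$$
for its $\partial$-eigenvalue. The dual state $E^*$ has $y(E^*)=-y(E)$.

For a permutation $\sigma$ of $I$, put
$$
\operatorname{Tr}_\sigma(E)=\prod_{\text{cycles }(e_1\dots e_l)\text{ of }\sigma}\operatorname{tr}(E_{e_1}\cdots E_{e_l}).
$$
By the multiplication rule, this is zero unless $j_e=i_{\sigma e}$ for all $e$ and the labels $a_e$ sum to zero on each cycle. When these conditions hold,
$$
\operatorname{Tr}_\sigma(E)=1+\varepsilon\,\Omega_\sigma(a),\qquad
\Omega_\sigma(a)=\sum_{(e_1\dots e_l)}\ \sum_{j<k}\omega(a_{e_j},a_{e_k}).
$$
A 2-cycle contributes $0$ to $\Omega_\sigma$. A 3-cycle $(e_1e_2e_3)$ contributes $\omega(a_{e_1},a_{e_2})$.

Let $\dagger$ be the $\Bbbk$-automorphism of $R$ with $\varepsilon^\dagger=-\varepsilon$. The nonvanishing conditions for $(\sigma^{-1},E^*)$ are the same as those for $(\sigma,E)$, and $\Omega_{\sigma^{-1}}(-a)=-\Omega_\sigma(a)$. Hence
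$$
\operatorname{Tr}_{\sigma^{-1}}(E^*)=\operatorname{Tr}_\sigma(E)^\dagger. \tag{2}
$$

For permutations $\sigma,\alpha$ of $I$ and a polynomial $f\in\Bbbk[y_e:e\in I]$, define
$$
[\sigma,\alpha;f]=\sum_E\operatorname{Tr}_\sigma(E)\operatorname{Tr}_{\alpha^{-1}}(E^*)\,f(y(E)).
$$
Using (2), we obtain the **face formula**
$$
[\sigma,\alpha;f]=\sum_i\sum_a\Bigl(1+\varepsilon\bigl(\Omega_\sigma(a)-\Omega_\alpha(a)\bigr)\Bigr)\,
f\bigl((a_e+x_{i_e}-x_{i_{\sigma e}})_{e\in I}\bigr). \tag{3}
$$
Here $i:I\to L$ runs over the colourings that are constant on each cycle of $\alpha\sigma^{-1}$. We call these cycles *faces*. The labelling $a\in K^I$ runs over those that sum to zero on every cycle of $\sigma$ and of $\alpha$.

Substituting $E\mapsto E^*$ and using (2) again, we obtain the **inversion formula**
$$
[\sigma^{-1},\alpha^{-1};f]=(-1)^u\,[\sigma,\alpha;f]^\dagger
\qquad(f\text{ homogeneous of degree }u). \tag{4}
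$$
The substitution preserves the set of colours that a state uses. Formulas (3) and (4) are the twisted counterparts of the two facts from [KKLS] quoted in the introduction.

### Jacobi diagrams

Let $\Gamma$ be a connected bipartite trivalent graph with edge set $I$, with $N$ black and $N$ white vertices. Fix a cyclic order at each vertex. A *flow* is a function on $I$ whose values sum to zero at every vertex.

A *rotation* of $\Gamma$ is a pair $(\sigma,\alpha)$ of permutations of $I$ such that the cycles of $\sigma$ are the triples of edges at the black vertices, and the cycles of $\alpha$ are the triples at the white vertices. Its *sign* is $(-1)^k$, where $k$ is the number of cycles of $\sigma$ and of $\alpha^{-1}$ that disagree with the fixed cyclic orders.

For a monomial $f=\prod y_e^{n_e}$ of degree $u\geq1$, let $X_f$ be the connected Jacobi diagram obtained by attaching $n_e$ legs to each edge $e$. The free ends of the legs are placed on the circle in any fixed order. Each new vertex is oriented as (leg, white side, black side). The degree of $X_f$ is $N+u$. Extend $f\mapsto X_f$ linearly to homogeneous polynomials over $\mathbb F_p$.

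For any $f\in\Bbbk[y_e]$, put
$$
Z_L(f)=\sum_{\text{rotations }(\sigma,\alpha)}\operatorname{sign}(\sigma,\alpha)\,[\sigma,\alpha;f].
$$

**Lemma 2.** *Let $f$ be homogeneous of degree $u$.*

1. *If $u\ge 1$ and $f$ has coefficients in $\mathbb F_p$, then $X_f(d)=Z_L(f)$ for the Lie algebra $\mathfrak g_L$.*
2. *If $u$ is even, then $Z_L(f)\in\Bbbk$. If $u$ is odd, then $Z_L(f)\in\varepsilon\Bbbk$.*

*Proof.* (1) Each internal edge of $X_f$ carries the tensor $\sum_E E\otimes E^*+c\otimes d+d\otimes c$. The last two terms put $c$ into a trivalent vertex, so they contribute zero.

By (1), a leg labelled $d$ acts on its edge as $\partial$. So the edge $e$ of $\Gamma$ contributes $\sum_{E_e} y_e^{n_e}\,E_e\otimes E_e^*$, with $E_e$ at its black end and $E_e^*$ at its white end. Again by (1), each vertex of $\Gamma$ contributes the difference of the traces taken in its two cyclic orders. Expanding the product of these differences gives $Z_L(f)$.

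(2) The graph has an even number of vertices, so $(\sigma,\alpha)$ and $(\sigma^{-1},\alpha^{-1})$ have the same sign. By (4), $Z_L(f)=(-1)^uZ_L(f)^\dagger$. ∎

Note also that $y(E)$ is a flow for every state $E$ that contributes to $Z_L$. Indeed, at each vertex the labels $a_e$ sum to zero and the differences $x_{i_e}-x_{j_e}$ telescope.

## 5. Proof of Theorem A

Take $\Gamma=K_{3,3}$ and $L=\mathbb Z/3$. Write the edges as $(v,v')\in(\mathbb Z/3)^2$, where $v$ is the black end and $v'$ is the white end. Choose $s,t\in K$ with $\omega(s,t)\neq0$. Consider the state
$$
E^\circ_{(v,v')}=E^{\,a_{vv'}}_{\,v+v',\ v+v'+1},\qquad
(a_{vv'})=\begin{pmatrix}s&t&-s-t\\-s&-t&s+t\\0&0&0\end{pmatrix}.
$$
The rows and columns of this matrix sum to zero. The colours of $E^\circ$ are compatible with exactly one rotation, namely
$$
\sigma(v,v')=(v,v'+1),\qquad\alpha(v,v')=(v+1,v').
$$
For this rotation,
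$$
\Omega_\sigma(a)=\sum_v\omega(a_{v0},a_{v1})=2\omega(s,t),\qquad
\Omega_\alpha(a)=\sum_{v'}\omega(a_{0v'},a_{1v'})=0 .
$$
So $E^\circ$ contributes $\pm\bigl(1+2\varepsilon\omega(s,t)\bigr)f(y(E^\circ))$ to $Z_L(f)$.

We now choose $f$ so that no other state contributes. The operator $\partial$ has $7q$ distinct eigenvalues in $\Bbbk$: the $q$ elements of $K$, and the $6q$ elements $a+x_i-x_j$ with $i\ne j$. Each eigenvalue of the second kind belongs to exactly one basis vector.

For each of the four edges $e\in\{0,1\}^2$, let $P_e$ be the polynomial over $\Bbbk$ of degree $7q-1$ that equals $1$ at $y_e(E^\circ)$ and vanishes at all other eigenvalues. Put $f=\prod_e P_e(y_e)$.

A flow on $K_{3,3}$ is determined by its values on these four edges. So any state $E$ that contributes to $Z_L(f)$ has $y(E)=y(E^\circ)$. All nine of these eigenvalues are of the second kind, so $E=E^\circ$. Therefore
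$$
Z_L(f)=\pm\bigl(1+2\varepsilon\,\omega(s,t)\bigr)\notin\Bbbk .
$$

Since $Z_L$ is $\Bbbk$-linear, some monomial $f_0$ occurring in $f$ has $Z_L(f_0)\notin\Bbbk$. Its degree $u$ is at most $28q-4$, and $u$ is odd by Lemma 2(2). By Lemma 2(1), $X_{f_0}(d)\neq0$. By Lemma 1,
$$
X_{f_0}\ne\overline{X_{f_0}}\quad\text{in }\mathcal A_n\otimes\mathbb F_p,\qquad n=u+3<28p^2 .
$$
Hence some chord diagram $D$ in the expansion of $X_{f_0}$ differs from $\overline D$ in $\mathcal A_n\otimes\mathbb F_p$.

Finally, choose $W_0:\mathcal A_n\to\mathbb F_p$ with $W_0(D)\ne W_0(\overline D)$. Then $D'\mapsto W_0(D')-W_0(\overline{D'})$ is a nonzero odd weight system. ∎

## 6. Proof of Theorem B

We use the hexagonal grid on a torus. Let $r\ge4$ with $p\nmid r$, and put
$$
G=(\mathbb Z/r)^2,\qquad N=r^2,\qquad g_0=(0,0),\quad g_1=(1,0),\quad g_2=(0,1).
$$
The graph $\Gamma$ has a black and a white copy of $G$ as its vertices, and edge set $I=G\times\mathbb Z/3$. The edge $(v,h)$, said to be of *type* $h$, joins the black vertex $v$ to the white vertex $v+g_h$. The graph is connected, and each vertex meets one edge of each type.

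Define a rotation by
$$
\sigma_0(v,h)=(v,h+1),\qquad \alpha_0(v,h)=(v+g_h-g_{h-1},\,h-1),
$$
and fix the cyclic orders so that it has sign $+1$. We have
$$
\alpha_0\sigma_0^{-1}(v,h)=(v+g_{h-1}-g_{h+1},\,h+1).
$$
So the faces of this rotation are the $N$ fibres of the map $\varphi:I\to G$ given by $\varphi(v,h)=v-g_{h+1}$.

### Step 1. The rotations with the most faces

**Lemma 3.** *Every rotation of $\Gamma$ other than $(\sigma_0,\alpha_0)$ and $(\sigma_0^{-1},\alpha_0^{-1})$ has fewer than $N$ faces.*

*Proof.* Let $(e_1\dots e_l)$ be a face of a rotation $(\sigma,\alpha)$, with indices taken modulo $l$. Put $e_k'=\sigma^{-1}e_k$, so that $e_{k+1}=\alpha e_k'$. Let $h_k$ and $h_k'$ be the types of $e_k$ and $e_k'$.

The edge $e_k'$ shares its black end with $e_k$ and its white end with $e_{k+1}$, and it differs from both. Hence
$$
h_k'\notin\{h_k,h_{k+1}\}.
$$
The walk around the face closes up, so $\sum g_{h_k'}=\sum g_{h_k}$ in $G$. If $l\le3$, then $l<r$, and this forces the multisets $\{h_k\}$ and $\{h_k'\}$ to coincide. That is impossible for $l\le2$. So every face has length at least $3$, and there are at most $|I|/3=N$ faces.

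Suppose there are exactly $N$ faces. Then every face has $l=3$ and $h_k'=h_{k+2}$. Thus $h_1,h_2,h_3$ are distinct, so $h_{k+1}=h_k+\eta$ for some $\eta=\pm1$. On the edge $e_k'$, the permutation $\sigma$ changes the type by $\eta$ and $\alpha$ changes it by $-\eta$.

So the rotation either agrees with $(\sigma_0,\alpha_0)$ at both ends of $e_k'$ or disagrees with it at both ends. Every edge occurs as some $e_k'$, and $\Gamma$ is connected. Hence the rotation agrees everywhere or disagrees everywhere. ∎

### Step 2. Flows and their area

Work over any field of characteristic $p$. For a function $z$ on $G$, put
$$
(\delta z)_{(v,h)}=z_{\varphi(v,h)}-z_{\varphi(v,h+1)}=z_{v-g_{h+1}}-z_{v-g_{h+2}} .
$$
Let $\gamma(s,t)$ take the values $s,\ t,\ -s-t$ on the edges of types $0,1,2$. Both $\delta z$ and $\gamma(s,t)$ are flows.

**Lemma 4.** *Every flow has the form $\delta z+\gamma(s,t)$, where $s,t$ are unique and $z$ is unique up to an additive constant. For a $K$-valued flow $a=\delta z+\gamma(s,t)$,*
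$$
\Omega_{\sigma_0}(a)-\Omega_{\alpha_0}(a)=2N\,\omega(s,t).
$$

*Proof.* The space of flows is the cycle space of $\Gamma$, of dimension $3N-2N+1=N+1$. The kernel of $\delta$ consists of the constants, so its image has dimension $N-1$. The sum of $\delta z$ over the edges of any one type is $0$. The sums of $\gamma(s,t)$ over the edges of types $0$ and $1$ are $Ns$ and $Nt$. Since $p\nmid N$, the first claim follows.

The permutation $\sigma_0$ raises types and $\alpha_0$ lowers them. Hence
$$
\begin{aligned}
\Omega_{\sigma_0}(a)-\Omega_{\alpha_0}(a)
&=\sum_v\omega\bigl(a_{(v,0)},\ a_{(v,1)}+a_{(v-g_1,1)}\bigr)\\
&=\sum_v\omega\bigl(s+z_{v-g_1}-z_{v-g_2},\ 2t+\zeta_v\bigr),
\end{aligned}
$$
where $\zeta_v=z_{v-g_2}-z_v+z_{v-g_1-g_2}-z_{v-g_1}$. The terms that pair $s$ or $t$ with values of $z$ sum to zero over $v$.

Put $\beta(g)=\sum_v\omega(z_v,z_{v+g})$, so that $\beta(-g)=-\beta(g)$. Expanding gives
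$$
\sum_v\omega(z_{v-g_1},\zeta_v)=\beta(g_1-g_2)-\beta(g_1)-\beta(g_2)=\sum_v\omega(z_{v-g_2},\zeta_v).
$$
These two sums cancel, leaving $2N\omega(s,t)$. ∎

Put $\xi_v=z_v-z_0$ for $0\ne v\in G$. By Lemma 4, the functions $\xi_v,s,t$ are linear coordinates on the space of flows, defined over $\mathbb F_p$. Extend them once and for all to linear forms in the $y_e$ over $\mathbb F_p$. Every homogeneous $f\in\mathbb F_p[\xi,s,t]$ then defines an element $X_f$. We write $f(z,s,t)$ for the value of $f$ on the flow $\delta z+\gamma(s,t)$.

### Step 3. The terms that use all colours

Take $L=G$ and $\Bbbk=K(x_v:v\in G)$. Put
$$
Z^{\rm top}(f)=\sum_{S\subseteq G}(-1)^{N-|S|}Z_S(f).
$$
By inclusion and exclusion, this keeps exactly those terms of (3) in which all $N$ colours occur. By Lemma 3, only two rotations have such terms.

For $(\sigma_0,\alpha_0)$, the surviving colourings are $i=\pi\circ\varphi$, where $\pi$ is a permutation of $G$. The argument of $f$ in (3) is then $a+\delta x^\pi$, where $x^\pi_v=x_{\pi(v)}$. The contribution of the inverse rotation is given by (4). So for $f$ homogeneous of odd degree, Lemma 4 gives
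$$
Z^{\rm top}(f)=4N\varepsilon\sum_\pi\ \sum_{\substack{b\in K^G\\ b_0=0}}\ \sum_{s,t\in K}\omega(s,t)\,f(x^\pi+b,\,s,\,t). \tag{5}
$$
If (5) is nonzero, then some $Z_S(f)$ is nonzero. Lemmas 2 and 1 then give $X_f\ne\overline{X_f}$ over $\mathbb F_p$.

### Step 4. Many polynomials with nonzero value

Number the elements of $G$ as $v_1,\dots,v_N$. Put
$$
\tilde z_j=z_{v_j}-N^{-1}\sum_v z_v,\qquad
\Delta=\prod_{j<k}(\tilde z_j-\tilde z_k),\qquad
\Lambda=\prod_j\tilde z_j^{\,N-j}.
$$
These lie in $\mathbb F_p[\xi]$.

Let $\mathrm e_2,\dots,\mathrm e_N$ be the elementary symmetric polynomials in the $\tilde z_j$. They are algebraically independent, since over $\overline{\mathbb F}_p$ they take every tuple of values. Let $V_\nu$ be the part of $\mathbb F_p[\mathrm e_2,\dots,\mathrm e_N]$ that is homogeneous of degree $\nu$ in $z$.

Fix an odd $\nu$ and an integer $\ell\ge0$. For $H\in V_\nu$, define
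$$
f_H=s^{\,q-2+(q-1)\ell}\ t^{\,q-p-1}\ \prod_{v\ne0}\xi_v^{\,q-1}\cdot(\Delta\Lambda H)^q .
$$
The map $H\mapsto f_H$ is $\mathbb F_p$-linear. The exponents of $s$ and $t$ are both odd, and $\deg(\Delta\Lambda)=N(N-1)$ is even. So $f_H$ has odd degree. The degree of $X_{f_H}$ is
$$
n=N+\deg f_H=q(N^2+\nu)+(q-1)\ell+q-p-2. \tag{6}
$$

**Lemma 5.** *If $H\ne0$, then $Z^{\rm top}(f_H)\ne0$.*

*Proof.* Recall that $\sum_{b\in K}b^j$ equals $-1$ if $j$ is a positive multiple of $q-1$, and equals $0$ for all other $j\ge0$.

The sum over $s,t$ in (5) factors out. Since $0<q-p<q-1$, it equals
$$
\sum_s s^{(q-1)(\ell+1)}\sum_t t^{\,q-1}-\sum_s s^{\,p+q-2+(q-1)\ell}\sum_t t^{\,q-p}=1 .
$$

Lucas' theorem gives $\binom{qj+q-1}{q-1}\equiv1\pmod p$ for every $j\ge0$. Hence
$$
\sum_{b\in K}(\xi+b)^{qj+q-1}=-\xi^{qj}+\text{terms of lower degree}.
$$
In $(\Delta\Lambda H)^q$ every exponent of every $\xi_v$ is divisible by $q$. Apply the last identity to each variable in each monomial. It shows that the sum over $b$ in (5) equals
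$$
(-1)^{N-1}(\Delta\Lambda H)(x^\pi)^q
$$
plus terms of lower total degree in $x$.

Finally, $H$ is symmetric and $\Delta$ is alternating. The Vandermonde identity gives $\sum_\pi\operatorname{sgn}(\pi)\Lambda(x^\pi)=\Delta(x)$, so $\sum_\pi(\Delta\Lambda H)(x^\pi)=\Delta(x)^2H(x)$. Raising to the power $q$ is additive. Therefore the part of $Z^{\rm top}(f_H)$ of highest degree in $x$ is
$$
(-1)^{N-1}\,4N\varepsilon\,\bigl(\Delta(x)^2H(x)\bigr)^q,
$$
which is nonzero. ∎

By Lemma 5 and Step 3, the linear map
$$
V_\nu\to\mathcal A_n\otimes\mathbb F_p,\qquad H\mapsto X_{f_H}-\overline{X_{f_H}},
$$
is injective, with $n$ given by (6).

### Step 5. Choice of parameters

Let $n$ be large. Let $r$ be the largest integer such that
$$
p\nmid r,\qquad r\not\equiv n\pmod 2,\qquad 2qr^4+q^2\le n .
$$
Among any four consecutive integers, at least one satisfies the first two conditions. Hence
$$
N=r^2=(1+o(1))\,\frac{\sqrt n}{\sqrt2\,p}.
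$$

Choose $0\le\ell<q$ with $n\equiv-\ell-p-2\pmod q$. Then (6) determines an integer $\nu$. Reducing (6) modulo $2$ gives $\nu\equiv n+N$, so $\nu$ is odd. Since $(q-1)\ell+q-p-2\le q^2$, we also have $\nu\ge N^2$.

The dimension of $V_\nu$ is the number of partitions of $\nu$ into parts from $\{2,\dots,N\}$. Every subset of $\{4,\dots,N\}$ has sum at most $\nu-2$, so it can be completed to such a partition by parts $2$ and $3$. Thus
$$
\dim V_\nu\ge2^{N-3}\ge2^{\sqrt n/(2p)}
$$
for large $n$. Each $X_{f_H}$ is a combination of connected diagrams, so Theorem B follows. ∎

## 7. Proof of Corollary C

(1) Take $f_0$ and $u$ from Section 5. Let $\mathcal B$ be the integral group of connected four-loop open Jacobi diagrams with $u$ legs, modulo AS and IHX. The graph $K_{3,3}$ has four loops, so $X\mapsto X(d)$ is a nonzero homomorphism from $\mathcal B$ to $R$. Since $pR=0$, we get $\mathcal B/p\mathcal B\ne0$.

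Kuperberg's theorem [Ku2, Theorem 1.1] says that connected diagrams with at most four loops and an odd number of legs vanish over $\mathbb Q$. Thus $\mathcal B\otimes\mathbb Q=0$. Since $\mathcal B$ is finitely generated, it is finite, and its order is divisible by $p$.

(2) Let $\mathcal A_n^-$ be the $(-1)$-eigenspace of reversal on $\mathcal A_n\otimes\mathbb Z[\tfrac12]$. It is a direct summand. By Theorem B,
$$
\dim_{\mathbb F_p}(\mathcal A_n^-\otimes\mathbb F_p)\ge2^{\sqrt n/(2p)}
$$
for large $n$.

Suppose that rational Vassiliev invariants do not detect orientation. Then $\mathcal A_n^-\otimes\mathbb Q=0$ by Kontsevich's theorem, so $\mathcal A_n^-$ is finite. Its subgroup of elements killed by $p$ therefore has the same dimension as $\mathcal A_n^-\otimes\mathbb F_p$. Inverting $2$ does not change $p$-torsion, so this subgroup embeds in $\mathcal A_n$.

The same argument applies without 1T. That group surjects onto $\mathcal A_n$, so the lower bound persists. Over $\mathbb Q$, omitting 1T only adjoins the one-chord diagram as a polynomial generator [BN], and this diagram is symmetric.

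(3) Let $W$ be the odd weight system of Theorem A. Suppose it is the symbol of an $\mathbb F_p$-valued Vassiliev invariant $v$. The invariant obtained by evaluating $v$ on the reversed knot has symbol $-W\ne W$. So the two invariants differ on some knot. ∎
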